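\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Haus}{\mathscr H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sd}{\mathsf d}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{I\!I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
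\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title[A Harnack inequality and ancient solutions]{A Harnack inequality for free boundary mean curvature flow, and ancient solutions without area bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an a priori estimate for embedded mean curvature flow, closed or with free boundary, in every dimension: the heat kernel of the flow is $\frac12$-H\"older continuous in its base point with respect to the ambient distance. The constant does not depend on the area, the curvature or the topology of the flow. As consequences we obtain a Harnack inequality and a strong maximum principle for two solutions that may both be arbitrarily singular. In positively curved manifolds, such as the unit ball and the round sphere, we show that any two disjoint ancient solutions have backward limits that overlap in a set of definite measure. If both are smooth with bounded area, their backward limits agree up to a constant factor.
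\end{abstract}

\maketitle

\section{Introduction}

Minimal hypersurfaces are the critical points of area, mean curvature flow is the negative gradient flow of area, and ancient solutions play the part of the flow lines in Morse theory. Bourni and Franz \cite{BF} made this picture precise in manifolds with convex boundary, following the work of Choi and Mantoulidis \cite{ChM} in the closed case. They showed that a smooth free boundary minimal hypersurface of index $I$ emits an $I$-parameter family of ancient solutions, and that this family contains every solution converging to it sufficiently fast.

In \cite[Section 1.2]{BF} they ask what can be said if backward convergence is not assumed. They point out that the backward limit might be singular, that the area might be unbounded, and that the solution might fill up the ambient manifold. In the first case one cannot linearize at the limit, and in the other two even the compactness theorem for Brakke flows is unavailable. What remains is the avoidance principle. This controls the \emph{least} distance between two solutions, but it says nothing about how they are placed away from their closest points.

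In this paper we prove estimates that are much stronger than the avoidance principle and hold in the same generality. Let $(M^{m+1},g)$ be compact and connected, with convex or empty boundary, and let $d$ be its distance. Let $k$ be the minimum of its Ricci curvature, except that for strictly convex domains of $\R^{m+1}$ we take for $k$ a positive constant specified in Section \ref{sec:defs}. Set $\omega(t)=\max\{1,t^{-m/2}\}$. Throughout, $C$ denotes constants that depend \emph{only on $(M,g)$}.

\begin{alphatheorem}[cf.\ Theorem \ref{thm:smooth}]\label{thmA}
Let $\{\Sigma_t\}_{t\in[0,T]}$ be an embedded free boundary mean curvature flow in $M$, and let $F\colon M\to\R$ be Lipschitz. Let $u$ solve the heat equation on the flow, with Neumann boundary condition and initial value $F|_{\Sigma_0}$. Then
\[
|u(x,t)-u(y,t)|^2\le C\,\omega(t)\,e^{-kt}\,d(x,y)\int_M|\nabla F|^2\qquad\text{for all }x,y\in\Sigma_t\,.
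\]
\end{alphatheorem}

The distance here is the ambient one. The points $x$ and $y$ may lie on different sheets or on different components, and $T$ may be arbitrarily close to a singular time. Since nothing about the flow enters the constant, the estimate passes to weak solutions, where it gives the following result. By a \emph{solution} we mean a smooth embedded flow or a weak solution in the sense of Section \ref{sec:weak}. Weak solutions include level set flows and, in closed manifolds, the supports of integral Brakke flows and of stationary integral varifolds. We write $\Haus^m_\infty$ for the Hausdorff content.

\begin{alphatheorem}[cf.\ Theorem \ref{thm:harnack}, Corollaries \ref{cor:avoid} and \ref{cor:smp}]\label{thmB}
Let $K^1_t$ and $K^2_t$ be disjoint solutions, both smooth or both weak. Fix $t,\delta>0$ and put $V(\delta)=\Vol\{0<d(\cdot,K^1_0)<\delta\}$. If
\[
\Haus^m_\infty\bigl(\{z\in K^2_0 : d(z,K^1_0)<\delta\}\bigr)\le\frac{1}{C\omega(t)}\,,
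\qquad\text{then}\qquad
d(K^1_t,K^2_t)\ge\frac{e^{kt}}{C\omega(t)}\,\frac{\delta^2}{V(\delta)}\,.
\]
In particular, if two limits of disjoint solutions touch at some time, then at each earlier time they share a set of positive $\Haus^m$-measure.
\end{alphatheorem}

The lower bound does not involve the initial distance $d(K^1_0,K^2_0)$. At a fixed time it is always at least a multiple of $\delta^2$. If $V(\delta)\le A\delta$, it is linear in $\delta$, as in the weak Harnack inequality for a positive Jacobi field.

Our last result concerns ancient solutions when $k>0$. A \emph{backward limit} is a limit of the time slices along a sequence $s_j\to-\infty$.

\begin{alphatheorem}[cf.\ Theorems \ref{thm:ancientweak} and \ref{thm:ancientsmooth}]\label{thmC}
Suppose that $M$ has positive Ricci curvature or is a strictly convex domain of $\R^{m+1}$. Consider two disjoint nonempty ancient solutions, both smooth or both weak, and their backward limits along a common sequence.
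\begin{enumerate}
\item The two Hausdorff limits share a set of $\Haus^m_\infty$-content at least $1/C$.
\item If the solutions are smooth and one has bounded area, then the limit of its area measure is supported in the Hausdorff limit of the other.
\item If the solutions are smooth and both have bounded area, then the limits of their area measures are proportional.
\end{enumerate}
\end{alphatheorem}

No regularity of the limits is assumed, and (1) requires no bound on either solution. The avoidance principle gives only one common point.

All three theorems come from one monotonicity formula. The tangent planes of an \emph{embedded} flow extend to a single-valued field on $M$. The heat equation on the flow is therefore the restriction of an equation $u_t=\Delta u-\nabla^2u(\nu,\nu)$ on $M$, with $|\nu|\le1$. This equation is degenerate, and we have no control on the derivatives of $\nu$. However, its solutions satisfy $|u_t-\Delta u|\le|\nabla^2u|$. We show that this inequality alone makes the measure $|\nabla u|^2\,d\!\Vol$ obey Huisken's monotonicity formula, as if it were the area measure of an $m$-dimensional flow. Morrey's lemma then gives the H\"older estimate.

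\subsection{Further literature}

For curves, embeddedness is made quantitative by Huisken's distance comparison principle \cite{Hu98}, and for mean convex hypersurfaces by Andrews' noncollapsing estimate \cite{An}. For surfaces in $\R^3$, Bamler and Kleiner \cite{BK} control the separation of sheets in their proof of the multiplicity one conjecture; see also \cite{SWX}. Theorem \ref{thmA} is an estimate of this kind that needs no restriction on the dimension, the genus or the sign of the mean curvature.

Strong maximum principles for singular minimal hypersurfaces are due to Simon \cite{Si}, Solomon and White \cite{SW}, Ilmanen \cite{Il96} and Wickramasekera \cite{Wi}. A parabolic version, in which one of the two flows is smooth, is in \cite{CHHW}. Harnack inequalities for almost flat solutions go back to Caffarelli and C\'ordoba \cite{CC} and Savin \cite{Sa}. Colding and Minicozzi \cite{CM} derive differential inequalities, and local Harnack inequalities, for the distance between minimal hypersurfaces and flows. We know of no earlier Harnack inequality that assumes neither regularity, flatness nor an area bound for either solution. Theorem \ref{thmC} is a strong parabolic form of Frankel's theorem \cite{Fr}. For a static solution, Theorem \ref{thmA} recovers the eigenvalue bound of Choi and Wang \cite{CW}, whose free boundary counterpart is due to Fraser and Li \cite{FL}.

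The proof borrows several known ideas. The integration by parts is a weighted form of Reilly's formula \cite{Re}. The inequality $|u_t-\Delta u|\le|\nabla^2u|$ is the borderline case of a Cordes condition \cite{Co,Ta}. The weights are Huisken's \cite{Hu90}, reflected at the boundary as in \cite{Bu,Ed}. Finally, the representation of level set flow by martingales that stay on level sets is due to Buckdahn, Cardaliaguet and Quincampoix \cite{BCQ} and to Soner and Touzi \cite{ST}. What we add to that representation is a uniform modulus of continuity in the starting point.

\subsection{Future directions}

Our results constrain ancient solutions without area bounds, but they do not classify them. In particular, we do not settle the question from \cite{BF} of whether an embedded mean convex ancient solution can have unbounded area. It would be interesting to identify the backward limits of the measures in Theorem \ref{thm:ancientsmooth} when the area is unbounded. Theorem \ref{thmA} also shows, in every dimension, that two sheets can come together only if their heat kernels are almost equal. This is an obstruction to higher multiplicity, but it does not prove the multiplicity one conjecture, because the sheets could be joined by many necks.

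\subsection{Plan of the paper}

Section \ref{sec:defs} fixes the notation. In Section \ref{sec:mono} we prove the monotonicity formula and derive estimates for linear equations on $M$. In Section \ref{sec:kernels} we transfer them to smooth flows and to level set flows. Section \ref{sec:harnack} contains the Harnack inequality, and Section \ref{sec:ancient} the results on ancient solutions.

\section{Definitions and notation}\label{sec:defs}

Let $m\ge1$. We denote by $\eta$ the outward unit normal of $\partial M$ and set $\II(X,Y)=\sk{\nabla_X\eta}{Y}$. We assume $\II\ge0$. A function $f$ is \emph{Neumann} if $\partial_\eta f=0$ on $\partial M$. All boundary conditions are void if $\partial M=\emptyset$. The symbols $\nabla$ and $\Delta$ refer to $M$, and $B_r(y)$ is an open ball of $M$.

If $M\subset\R^{m+1}$ is a domain with $\II>0$, we fix $a>0$ so small that
\begin{equation}\label{eq:a}
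a|x|^2\le m/2\quad\text{on }M\,,\qquad \II\ge a|x|\,g\quad\text{on }\partial M\,,
\end{equation}
and we put $k=am/2$. In all other cases $k\in\R$ is the minimum of the Ricci curvature.

The content $\Haus^m_\infty(S)$ is the infimum of $\sum r_i^m$ over all countable covers of $S$ by balls of radii $r_i$. Thus, if a measure satisfies $\mm(B_r(y))\le\Lambda r^m$ for all $y$ and $r$, then $\mm(S)\le\Lambda\Haus^m_\infty(S)$ for every Borel set $S$.

\subsection{Smooth solutions}

An \emph{embedded flow} is a smooth family of compact, properly embedded hypersurfaces $\Sigma_t\subset M$ that move by mean curvature and meet $\partial M$ orthogonally. They need not be connected or two-sided. The union of two disjoint embedded flows is again one.

A function $u$ on the flow is \emph{caloric} if $\partial_tu=\Delta_{\Sigma_t}u$ and $\partial_\eta u=0$ on $\partial\Sigma_t$. Here $\partial_t$ is taken along the normal trajectories. If $\bar u$ extends $u$ to spacetime and $\nu$ is a local unit normal, then on the flow
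\begin{equation}\label{eq:restrict}
\partial_tu-\Delta_{\Sigma_t}u=\partial_t\bar u-\Delta\bar u+\nabla^2\bar u(\nu,\nu)\,.
\end{equation}
For $s<t$ and $x\in\Sigma_t$, the \emph{heat kernel} $\mm_{x,t;s}$ is the probability measure on $\Sigma_s$ such that $u(x,t)=\int u(\cdot,s)\,d\mm_{x,t;s}$ for all caloric $u$. It is supported on the component that flows to $x$.

\subsection{Weak solutions}\label{sec:weak}

Whenever we speak of weak solutions, we assume that $M$ is closed or is a convex domain of $\R^{m+1}$. Consider the equation
\begin{equation}\label{eq:levelset}
U_t=\Delta U-\frac{\nabla^2U(\nabla U,\nabla U)}{\varepsilon^2+|\nabla U|^2}\,,\qquad\partial_\eta U=0\,.
\end{equation}
We use the following standard facts \cite{ES,CGG,Il92,Hu89,GS}.

For $\varepsilon=0$ and continuous initial data $U_0$, there is a unique viscosity solution $U$. The set $\{U(\cdot,t)=c\}$ depends only on $\{U_0=c\}$, and is called its \emph{level set flow}. For $\varepsilon>0$ and smooth Neumann initial data, there is a classical solution for all time. If $\varepsilon\to0$ and these initial data converge uniformly to $U_0$, then the classical solutions converge to $U$ uniformly on bounded time intervals.

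A \emph{weak solution} is a family of compact sets $K_t\subset M$ such that, for all $s<t$, the set $K_t$ lies in the level set flow of $K_s$ at time $t-s$. For the fact that supports of Brakke flows have this property, see \cite[\S10]{Il94}.

\section{A monotonicity formula}\label{sec:mono}

\subsection{The identity}

For a positive function $\rho$ and a tangent vector $v$, we write
\[
\Q_v\rho=\Delta\rho-\nabla^2\rho(v,v)+\frac{\sk{\nabla\rho}{v}^2}{\rho}=\Delta\rho-\rho\,\nabla^2\log\rho\,(v,v)\,.
\]

\begin{proposition}\label{prop:identity}
Let $u$ and $\rho>0$ be smooth functions on $M\times(0,T]$, with $u$ Neumann. Let $v$ be any unit vector field with $\nabla u=|\nabla u|v$, and put $p=\sk{\nabla\log\rho}{\nabla u}$. Then
\begin{equation}\label{eq:identity}
\begin{split}
\frac{d}{dt}\int_M|\nabla u|^2\rho
&=\int_M\bigl(\rho_t+\Q_v\rho-\rho\Ric(v,v)\bigr)|\nabla u|^2
-\int_{\partial M}\bigl(\rho\II(\nabla u,\nabla u)+|\nabla u|^2\partial_\eta\rho\bigr)\\
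&\quad-\int_M\bigl((u_t+p)^2+|\nabla^2u|^2-(u_t-\Delta u)^2\bigr)\rho\,.
\end{split}
\end{equation}
In particular, the last integral is nonnegative whenever $|u_t-\Delta u|\le|\nabla^2u|$.
\end{proposition}

\begin{proof}
Integrating by parts and completing squares, we get
\begin{equation}\label{eq:step1}
\begin{split}
\frac{d}{dt}\int_M|\nabla u|^2\rho&=\int_M\rho_t|\nabla u|^2-2\int_Mu_t(\Delta u+p)\rho\\
&=\int_M\rho_t|\nabla u|^2+\int_M\bigl((u_t-\Delta u)^2-(\Delta u)^2-(u_t+p)^2+p^2\bigr)\rho\,.
\end{split}
\end{equation}
Let $S=du\otimes du-|\nabla u|^2g$ and $Y=\Div S=\Delta u\,\nabla u-\nabla_{\nabla u}\nabla u$. By Bochner's formula,
\[
\Div Y=(\Delta u)^2-|\nabla^2u|^2-\Ric(\nabla u,\nabla u)\,.
\]
On $\partial M$ the vector $\nabla u$ is tangential. Differentiating $\sk{\nabla u}{\eta}=0$ along it gives $\sk{Y}{\eta}=\II(\nabla u,\nabla u)$. Moreover, $S(\nabla\rho,\eta)=-|\nabla u|^2\partial_\eta\rho$. Two applications of the divergence theorem now yield
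\[
\int_M\rho\Div Y=\int_M\bigl(\nabla^2\rho(\nabla u,\nabla u)-|\nabla u|^2\Delta\rho\bigr)+\int_{\partial M}\bigl(\rho\II(\nabla u,\nabla u)+|\nabla u|^2\partial_\eta\rho\bigr)\,.
\]
We use these two formulas to replace $\int_M(\Delta u)^2\rho$ in \eqref{eq:step1}. Since $p^2\rho=|\nabla u|^2\sk{\nabla\rho}{v}^2/\rho$, the result is \eqref{eq:identity}.
\end{proof}

\subsection{Weights}

\begin{lemma}\label{lem:weights}
For each $y\in M$ there is a smooth Neumann function $\rho_y\colon M\times(0,1]\to[1,\infty)$ such that, for all $\tau\in(0,1]$,
\begin{enumerate}
\item $\rho_y(\cdot,\tau)\le C\tau^{-m/2}$ on $M$, and $\rho_y(\cdot,\tau)\ge C^{-1}\tau^{-m/2}$ on $B_{\sqrt\tau}(y)$;
\item $\Q_v\rho_y\le\partial_\tau\rho_y+C\tau^{-3/4}\rho_y$ whenever $|v|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\R^{m+1}$, the function $G(z,\tau)=\tau^{-m/2}e^{-|z|^2/4\tau}$ satisfies
\begin{equation}\label{eq:gauss}
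\Q_vG-\partial_\tau G=-\frac{1-|v|^2}{2\tau}\,G\,.
\end{equation}
Fix a small $r_0>0$ depending on $M$, and a radial cutoff function $\chi$ that equals $1$ on $\{|z|\le r_0\}$ and is supported in $\{|z|<2r_0\}$.

If $d(y,\partial M)<3r_0$, choose boundary normal coordinates, in which $M=\{z^{m+1}\ge0\}$ and $\eta=-\partial_{m+1}$. We normalize them so that the metric is Euclidean at the point $z_0$ representing $y$. Let $\bar z_0$ be the reflection of $z_0$ in $\{z^{m+1}=0\}$, and set
\[
\rho_y=1+(\chi^2G)(z-z_0,\tau)+(\chi^2G)(z-\bar z_0,\tau)\,.
\]
If $d(y,\partial M)\ge3r_0$, use normal coordinates at $y$ and omit the last term. In both cases $\rho_y$ is Neumann and satisfies (1).

By the Cauchy--Schwarz inequality, $\Q_v$ is subadditive, so we may treat the terms one at a time. Let $w$ be $z-z_0$ or $z-\bar z_0$. The Christoffel symbols are bounded, and $|g_{ij}-\delta_{ij}|\le C|z-z_0|\le C|w|$ on $M$. Hence \eqref{eq:gauss} gives, for $|v|_g\le1$,
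\[
(\Q_v-\partial_\tau)G(w,\tau)\le C\Bigl(\frac{|w|}{\tau}+\frac{|w|^3}{\tau^2}\Bigr)G(w,\tau)\,.
\]
The right-hand side is at most $C\tau^{-3/4}G$ where $|w|\le\tau^{5/12}$, and at most $C$ elsewhere. The terms containing derivatives of $\chi$ are supported in $\{|w|\ge r_0\}$. They are bounded by $C$, because $|\nabla\chi^2|^2/\chi^2=4|\nabla\chi|^2$. Since $\rho_y\ge1$, we obtain (2).
\end{proof}

\subsection{Estimates independent of the coefficients}

Let $N$ be a field of symmetric two-tensors on $M\times[0,T]$ that is H\"older continuous, and smooth for $t>0$. We call $N$ \emph{admissible} if $N\ge0$ and $\tr N<1$. The problem
\begin{equation}\label{eq:linear}
u_t=L_Nu:=\Delta u-\sk{N}{\nabla^2u}\,,\qquad\partial_\eta u=0\,,\qquad u(\cdot,0)=F
\end{equation}
is then uniformly parabolic. For smooth Neumann $F$ it has a classical solution, which is smooth for $t>0$. Such $F$ are dense in $C^0(M)$. By the maximum principle, there are therefore probability measures $\mm^N_{x,t}$ on $M$ with $u(x,t)=\int F\,d\mm^N_{x,t}$.

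\begin{definition}\label{def:regular}
Let $t>0$. A family $\{\mm_x\}$ of probability measures on $M$, indexed by the points of a subset of $M$, is \emph{$t$-regular} if
\begin{gather}
\mm_x(B_r(z))\le C\omega(t)\,r^m\,,\label{eq:frostman}\\
\Bigl|\int F\,d\mm_x-\int F\,d\mm_y\Bigr|^2\le C\omega(t)\,e^{-kt}\,d(x,y)\int_M|\nabla F|^2\label{eq:holder}
\end{gather}
for all indices $x,y$, all balls $B_r(z)$ and all Lipschitz functions $F$. Here $C$ is the constant, depending only on $M$, produced in the next proof.
\end{definition}

Both conditions are preserved under weak convergence of the measures.

\begin{proposition}\label{prop:linear}
For every admissible $N$ and every $t\in(0,T]$, the family $\{\mm^N_{x,t}\}_{x\in M}$ is $t$-regular.
\end{proposition}

\begin{proof}
A Lipschitz function can be approximated, both uniformly and in $W^{1,2}$, by smooth Neumann functions, for instance by the Neumann heat semigroup of $M$. So it suffices to prove \eqref{eq:holder} for smooth Neumann $F$. Let $u$ solve \eqref{eq:linear}. Since $|N|\le\tr N<1$, we have $|u_t-\Delta u|\le|\nabla^2u|$. Thus the last line of \eqref{eq:identity} may be dropped.

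We first claim that
\begin{equation}\label{eq:decay}
\int_M|\nabla u(\cdot,s)|^2\le Ce^{-ks}\int_M|\nabla F|^2\qquad\text{for }s\in[0,T]\,.
\end{equation}
If $k$ is the minimum of the Ricci curvature, take $\rho=1$ in \eqref{eq:identity}. If $M$ is a strictly convex Euclidean domain, take $\rho=e^{-a|x|^2/2}$. By \eqref{eq:a}, the boundary integral is then nonnegative, and $\Q_v\rho=(a^2|x|^2-am)\rho\le-k\rho$ for unit vectors $v$. In both cases \eqref{eq:decay} follows.

Next let $\sigma=\min\{t,1/2\}$, $y\in M$ and $r^2\le1/2$. For $s\in[t-\sigma,t]$ we apply \eqref{eq:identity} with the weight $\rho=\rho_y(\cdot,\tau)$, where $\tau=t+r^2-s$. Lemma \ref{lem:weights}(2) and the convexity of $\partial M$ give
\[
\frac{d}{ds}\int_M|\nabla u|^2\rho\le C\tau^{-3/4}\int_M|\nabla u|^2\rho\,.
\]
The function $\tau^{-3/4}$ is integrable on $(0,1]$. So Lemma \ref{lem:weights}(1) and \eqref{eq:decay} imply
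\[
r^{-m}\int_{B_r(y)}|\nabla u(\cdot,t)|^2\le C\sigma^{-m/2}\int_M|\nabla u(\cdot,t-\sigma)|^2\le C\omega(t)e^{-kt}\int_M|\nabla F|^2\,.
\]
This holds for every center $y$, and $\dim M=m+1$. Morrey's Dirichlet growth lemma \cite[Theorem 7.19]{GT} therefore bounds the $C^{1/2}$-seminorm of $u(\cdot,t)$, which is \eqref{eq:holder}. Near $\partial M$ we apply the lemma after reflecting in boundary normal coordinates.

It remains to prove \eqref{eq:frostman}, and we may assume $r^2\le1/2$. At each point, $N$ is a convex combination of tensors $v\otimes v$ with $|v|\le1$. Hence $L_N\rho_z\le\max_{|v|\le1}\Q_v\rho_z$. By Lemma \ref{lem:weights}(2), the function
\[
\Psi(\cdot,s)=e^{4C\tau^{1/4}}\rho_z(\cdot,\tau)\,,\qquad\tau=s+r^2\,,\quad s\in[0,\sigma]\,,
\]
is a Neumann supersolution of \eqref{eq:linear}. The solution with initial value $\Psi(\cdot,0)$ is thus at most $C\sigma^{-m/2}$ at time $\sigma$, and hence also at time $t$. Since $\Psi(\cdot,0)\ge C^{-1}r^{-m}$ on $B_r(z)$, we obtain \eqref{eq:frostman}.
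\end{proof}

\section{The heat kernel of a flow}\label{sec:kernels}

\subsection{Smooth flows}

The following statement contains Theorem \ref{thmA}.

\begin{theorem}\label{thm:smooth}
Let $\{\Sigma_s\}_{s\in[0,t]}$ be an embedded flow. Then its heat kernels $\{\mm_{x,t;0}\}_{x\in\Sigma_t}$ form a $t$-regular family.
\end{theorem}

\begin{proof}
We construct admissible fields $N_\varepsilon$ such that $\mm^{N_\varepsilon}_{x,t}\to\mm_{x,t;0}$ weakly for every $x\in\Sigma_t$. The theorem then follows from Proposition \ref{prop:linear}. In this proof, the constants $c,c',c_\gamma,c_\gamma'$ may depend on the flow. None of them appears in the conclusion.

Extend $M$ and the hypersurfaces smoothly a little beyond $\partial M$. Let $\sd$ be the signed distance to the extension of $\Sigma_s$. Because the flow is embedded, $\sd$ is smooth near the spacetime track and is locally well defined up to sign. Choose a cutoff function $0\le\zeta\le1$ that is supported in this neighborhood and equals $1$ near the track. Set
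\[
N_0=\zeta\,\nabla\sd\otimes\nabla\sd\,,\qquad N_\varepsilon=(1-\varepsilon)N_0\,,\qquad P=\partial_s-L_{N_0}\,.
\]
The field $N_\varepsilon$ is admissible for $0<\varepsilon<1$.

Let $q$ be a smooth function on $M\times[0,t]$ that equals $\sd^2$ near the track and is positive elsewhere. Near the track we have $Pq=2\sd\,(\partial_s\sd-\Delta\sd)$ and $(g-N_0)(\nabla q,\cdot)=0$. The function $\partial_s\sd-\Delta\sd$ vanishes on the track by the flow equation. The function $\partial_\eta\sd$ vanishes on $\partial\Sigma_s$ by the free boundary condition. It follows that
\begin{equation}\label{eq:q}
|Pq|+|(g-N_0)(\nabla q,\cdot)|\le cq\quad\text{on }M\,,\qquad|\partial_\eta q|\le cq\quad\text{on }\partial M\,.
\end{equation}
Fix a smooth function $\beta\ge1$ on $M$ with $\partial_\eta\beta\ge(c+1)\beta$ on $\partial M$. By \eqref{eq:q}, there is $c'>0$ such that, for all constants $\gamma,\Lambda>0$, the function $w=e^{c's}\beta\,(\gamma+\Lambda q)$ satisfies
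\begin{equation}\label{eq:w}
Pw\ge\gamma+\Lambda q\,,\qquad\partial_\eta w\ge\gamma+\Lambda q\,,\qquad w(\cdot,0)\ge\gamma+\Lambda q\,.
\end{equation}

Now let $F$ be a smooth Neumann function on $M$. Its restriction to $\Sigma_0$ satisfies the Neumann condition on $\partial\Sigma_0$. So the caloric function $u$ with this initial value is of parabolic class $C^{2,\alpha}$ up to $s=0$. Let $\bar u$ be an extension of $u$ to $M\times[0,t]$ of the same class. The three functions
\[
P\bar u\,,\qquad\partial_\eta\bar u\,,\qquad\bar u(\cdot,0)-F
\]
are continuous on their compact domains and vanish where $q=0$; for the first one this is \eqref{eq:restrict}. Hence, for every $\gamma>0$, there is $c_\gamma$ such that all three are bounded in absolute value by $\gamma+c_\gamma q$. We take $\Lambda=c_\gamma$ in $w$.

Let $u^\varepsilon$ solve \eqref{eq:linear} with $N=N_\varepsilon$. Replacing $N_0$ by $N_\varepsilon$ changes $Pw$ and $P\bar u$ by $O(\varepsilon)$. So \eqref{eq:w} and the maximum principle give $|u^\varepsilon-\bar u|\le w+c_\gamma'\varepsilon s$. For $x\in\Sigma_t$ we have $q(x,t)=0$, and therefore
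\[
\limsup_{\varepsilon\to0}|u^\varepsilon(x,t)-u(x,t)|\le e^{c't}\beta(x)\,\gamma\,.
\]
Letting $\gamma\to0$ proves the weak convergence.
\end{proof}

\begin{remark}
Both embeddedness and codimension one are needed. Take two orthogonal hyperplanes in a flat torus, and let $F$ be the distance to the first one. The caloric function vanishes on the first hyperplane and becomes positive on the second, also along the intersection. In higher codimension, the normal projection has norm greater than $1$, so the sign in Proposition \ref{prop:identity} is lost.
\end{remark}

\begin{remark}
Suppose that $\Sigma$ is a compact embedded minimal hypersurface and that $\varphi$ is a nonconstant Neumann eigenfunction of its Laplacian with eigenvalue $\lambda$. Applying Theorem \ref{thmA} to $u=e^{-\lambda t}\varphi$ and letting $t\to\infty$ gives $\lambda\ge k/2$. In the closed case this is the bound of \cite{CW}.
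\end{remark}

\subsection{Level set flows}

\begin{theorem}\label{thm:levelset}
Let $U$ be the viscosity solution of \eqref{eq:levelset} with $\varepsilon=0$ and continuous initial data $U_0$, and let $t>0$. Then there is a $t$-regular family $\{\mm_x\}_{x\in M}$ such that each $\mm_x$ is supported in $\{U_0=U(x,t)\}$.
\end{theorem}

\begin{proof}
Let $U^j$ be classical solutions of \eqref{eq:levelset}, with $\varepsilon=\varepsilon_j\to0$, that converge uniformly to $U$ on $M\times[0,t]$. The field
\[
N_j=\frac{dU^j\otimes dU^j}{\varepsilon_j^2+|\nabla U^j|^2}
\]
is admissible, and $U^j$ solves \eqref{eq:linear} with $N=N_j$. For every constant $b$,
\[
(\partial_s-L_{N_j})(U^j-b)^2=-\frac{2\varepsilon_j^2|\nabla U^j|^2}{\varepsilon_j^2+|\nabla U^j|^2}\ge-2\varepsilon_j^2\,.
\]
Thus $(U^j-b)^2+2\varepsilon_j^2s$ is a Neumann supersolution. Choosing $b=U^j(x,t)$, we find
\begin{equation}\label{eq:variance}
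\int\bigl(U^j(\cdot,0)-U^j(x,t)\bigr)^2\,d\mm^{N_j}_{x,t}\le2\varepsilon_j^2t\,.
\end{equation}
By Proposition \ref{prop:linear}, the functions $x\mapsto\int F\,d\mm^{N_j}_{x,t}$ are equicontinuous for each Lipschitz $F$. Apply the Arzel\`a--Ascoli theorem to a countable set of such $F$ that is dense in $C^0(M)$. This gives a subsequence along which $\mm^{N_j}_{x,t}$ converges weakly, for every $x$, to a probability measure $\mm_x$. The limit family is $t$-regular, and \eqref{eq:variance} gives the statement about supports.
\end{proof}

\section{The Harnack inequality}\label{sec:harnack}

In this section, $K^1_s$ and $K^2_s$, $s\in[0,t]$, are disjoint solutions that are nonempty at time $t$. They are either both embedded flows or both weak solutions. We write
\[
V(\delta)=\Vol\{0<d(\cdot,K^1_0)<\delta\}\le\Vol(M)\,.
\]

\begin{theorem}\label{thm:harnack}
Let $x\in K^2_t$ and $\ell=d(x,K^1_t)$. There is a probability measure $\mm$ on $K^2_0$ that satisfies \eqref{eq:frostman} and, for every $\delta>0$,
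\begin{equation}\label{eq:harnack}
\Bigl(\int\min\{d(\cdot,K^1_0),\delta\}\,d\mm\Bigr)^2\le C\omega(t)\,e^{-kt}\,\ell\,V(\delta)\,.
\end{equation}
In particular, if $V(\delta)\le A\delta$ for all $\delta>0$, then
\begin{equation}\label{eq:weakharnack}
\mm\bigl\{d(\cdot,K^1_0)\ge\lambda\ell\bigr\}\le C\sqrt{A\,\omega(t)\,e^{-kt}}\;\lambda^{-1/2}\qquad\text{for all }\lambda>0\,.
\end{equation}
\end{theorem}

\begin{proof}
We first find a $t$-regular family such that $\mm_y$ is supported in $K^i_0$ whenever $y\in K^i_t$, for $i=1,2$. For embedded flows, apply Theorem \ref{thm:smooth} to their union. For weak solutions, apply Theorem \ref{thm:levelset} to
\[
U_0=\frac{d(\cdot,K^1_0)}{d(\cdot,K^1_0)+d(\cdot,K^2_0)}\,.
\]
Indeed, $K^1_0=\{U_0=0\}$ and $K^2_0=\{U_0=1\}$, so $U(\cdot,t)$ equals $0$ on $K^1_t$ and $1$ on $K^2_t$.

Choose $y\in K^1_t$ with $d(x,y)=\ell$, and put $\mm=\mm_x$. The function $F=\min\{d(\cdot,K^1_0),\delta\}$ vanishes on the support of $\mm_y$, and $\int_M|\nabla F|^2=V(\delta)$. Hence \eqref{eq:harnack} is a case of \eqref{eq:holder}. Chebyshev's inequality with $\delta=\lambda\ell$ gives \eqref{eq:weakharnack}.
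\end{proof}

The next two corollaries prove Theorem \ref{thmB}.

\begin{corollary}[Improved avoidance principle]\label{cor:avoid}
Let $S=\{z\in K^2_0:d(z,K^1_0)<\delta\}$. If $\Haus^m_\infty(S)\le(2C\omega(t))^{-1}$, then
\[
d(K^1_t,K^2_t)\ge\frac{e^{kt}}{4C\omega(t)}\,\frac{\delta^2}{V(\delta)}\,.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:harnack} at a point $x\in K^2_t$ closest to $K^1_t$. By \eqref{eq:frostman} we have $\mm(S)\le1/2$. So the left-hand side of \eqref{eq:harnack} is at least $\delta^2/4$.
\end{proof}

\begin{corollary}[Strong maximum principle]\label{cor:smp}
Let $(K^{1,j},K^{2,j})$ be a sequence of pairs as above, with $d(K^{1,j}_t,K^{2,j}_t)\to0$. Suppose that $K^{i,j}_0\to K^i$ in the Hausdorff distance for $i=1,2$. Then
\[
\Haus^m_\infty(K^1\cap K^2)\ge\frac1{C\omega(t)}\,.
\]
\end{corollary}

\begin{proof}
Let $\mm^j$ be the measures given by Theorem \ref{thm:harnack} at closest points. A subsequence converges weakly to a probability measure $\mm$ on $K^2$ that satisfies \eqref{eq:frostman}. Taking $\delta>\diam M$ in \eqref{eq:harnack}, we see that $\int d(\cdot,K^1)\,d\mm=0$. Hence $\mm(K^1\cap K^2)=1$, and \eqref{eq:frostman} gives the claim.
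\end{proof}

\begin{remark}
Let $\Omega^1,\Omega^2$ be disjoint open sets whose closures meet in an $\Haus^m$-null set. By Corollary \ref{cor:smp}, solutions that start from compact subsets of $\Omega^1$ and $\Omega^2$ are, at any time $t>0$, at a distance bounded below independently of the subsets. Parallel hyperplanes in a flat torus show that $\Haus^m$ is the right measure for this statement. They also show that the linear dependence on $\ell$ in \eqref{eq:weakharnack} is optimal.
\end{remark}

\section{Ancient solutions}\label{sec:ancient}

We now assume $k>0$. Ancient solutions are defined for $t\le0$ and are nonempty at time $0$. The two theorems of this section prove Theorem \ref{thmC}.

\begin{theorem}\label{thm:ancientweak}
Let $K^1_t$ and $K^2_t$ be disjoint ancient solutions, both smooth or both weak. For every $s\le-1$ there is a probability measure $\mm_s$ on $K^2_s$ such that
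\begin{equation}\label{eq:core}
\mm_s(B_r(z))\le Cr^m\quad\text{for all balls},\qquad\int d(\cdot,K^1_s)\,d\mm_s\le Ce^{ks/2}\,.
\end{equation}
Consequently:
\begin{enumerate}
\item If $s_j\to-\infty$ and $K^i_{s_j}\to K^i$ in the Hausdorff distance for $i=1,2$, then $\Haus^m_\infty(K^1\cap K^2)\ge1/C$.
\item If $\Vol\{0<d(\cdot,K^1_s)<\delta\}\le A\delta$ for all $\delta>0$, then the set of points of $K^2_s$ within distance $CAe^{ks}$ of $K^1_s$ has $\Haus^m_\infty$-content at least $1/C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:harnack} on the time interval $[s,0]$, at any point of $K^2_0$. We have $\omega(-s)=1$ and $\ell\le\diam M$. Taking $\delta>\diam M$ in \eqref{eq:harnack} gives \eqref{eq:core}. Statement (1) follows by passing to a weak limit of $\mm_{s_j}$, as in the proof of Corollary \ref{cor:smp}. Under the hypothesis of (2), inequality \eqref{eq:harnack} gives
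\[
\mm_s\{d(\cdot,K^1_s)\ge\delta\}\le C\sqrt{Ae^{ks}/\delta}\,.
\]
The right-hand side equals $1/2$ for $\delta=4C^2Ae^{ks}$, and the first bound in \eqref{eq:core} finishes the proof.
\end{proof}

\begin{remark}
The hypothesis of (2) holds if $M$ is closed and $K^1$ is the support of a stationary integral varifold, by the monotonicity formula for varifolds. So an ancient solution that avoids such a varifold approaches it exponentially fast on a set of definite size, with no convergence assumed in advance. The rate is sharp. In the unit sphere we have $k=m$, and the shrinking spheres $\{x_{m+2}=\frac12e^{mt}\}$ approach the equator at exactly this rate.
\end{remark}

Finally, we show that a smooth ancient solution carries a distinguished probability measure as $t\to-\infty$, whether or not its area is bounded. This measure is common to all of its components.

\begin{theorem}\label{thm:ancientsmooth}
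Let $\Sigma_t$ be an ancient embedded flow. Fix $x_0\in\Sigma_0$ and put $\mm_s=\mm_{x_0,0;s}$.
\begin{enumerate}
\item For $s+1\le t\le0$, $x\in\Sigma_t$ and every Lipschitz function $F$ on $M$,
\[
\Bigl|\int F\,d\mm_{x,t;s}-\int F\,d\mm_s\Bigr|\le Ce^{-k(t-s)/2}\|\nabla F\|_{L^2(M)}\,.
\]
\item Let $\Sigma'_t$ be a nonempty union of components of the flow, whose area $A(t)$ is bounded. Then, as $s\to-\infty$,
\[
\frac1{A(s)}\int_{\Sigma'_s}F-\int F\,d\mm_s\longrightarrow0\,,
\]
uniformly over all functions $F$ with Lipschitz constant at most $1$.
\end{enumerate}
In particular, let $\Sigma^1_t$ and $\Sigma^2_t$ be disjoint ancient embedded flows. If $\Sigma^2_t$ has bounded area, then
\[
\int_{\Sigma^2_s}d(\cdot,\Sigma^1_s)\longrightarrow0\qquad\text{as }s\to-\infty\,.
\]
If both have bounded area, then the difference of their normalized area measures tends weakly to zero.
\end{theorem}

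\begin{proof}
Let $u$ be the caloric function with value $F$ at time $s$. By Theorem \ref{thm:smooth},
\[
\osc_{\Sigma_t}u\le Ce^{-k(t-s)/2}\|\nabla F\|_{L^2(M)}\,.
\]
By the maximum principle, $u(x_0,0)=\int F\,d\mm_s$ lies between the minimum and the maximum of $u$ on $\Sigma_t$. This proves (1).

For (2), we may subtract a constant from $F$, so that $|u|\le\max|F|\le\diam M$. The boundary conditions give
\[
\frac{d}{dt}\int_{\Sigma'_t}u=-\int_{\Sigma'_t}|\vec H|^2u\,,\qquad A'(t)=-\int_{\Sigma'_t}|\vec H|^2\,.
\]
We integrate from $s$ to $s/2$ and use (1) at time $t=s/2$. For $s\le-2$ this yields
\[
\Bigl|\int_{\Sigma'_s}F-A(s)\int F\,d\mm_s\Bigr|\le C\bigl(A(s)-A(s/2)\bigr)+CA(s)\,e^{ks/4}\,.
\]
Since $A$ is monotone and bounded, the right-hand side tends to zero. As $A(s)\ge A(0)>0$, statement (2) follows.

For the last assertions, let $\Sigma_t=\Sigma^1_t\cup\Sigma^2_t$ and choose $x_0\in\Sigma^1_0$. Then $\mm_s$ is supported on $\Sigma^1_s$. The first assertion is (2) with $\Sigma'=\Sigma^2$ and $F=d(\cdot,\Sigma^1_s)$. The second follows by applying (2) to each of the two flows.
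\end{proof}

\begin{thebibliography}{99}

\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BF} T. Bourni and G. Franz, \emph{Ancient solutions to free boundary mean curvature flow}, arXiv:2602.08850.

\bibitem{BCQ} R. Buckdahn, P. Cardaliaguet and M. Quincampoix, \emph{A representation formula for the mean curvature motion}, SIAM J. Math. Anal. 33 (2001).

\bibitem{Bu} J. A. Buckland, \emph{Mean curvature flow with free boundary on smooth hypersurfaces}, J. Reine Angew. Math. 586 (2005).

\bibitem{CC} L. A. Caffarelli and A. C\'ordoba, \emph{An elementary regularity theory of minimal surfaces}, Differential Integral Equations 6 (1993).

\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).

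\bibitem{CW} H. I. Choi and A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).

\bibitem{CHHW} K. Choi, R. Haslhofer, O. Hershkovits and B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022).

\bibitem{ChM} K. Choi and C. Mantoulidis, \emph{Ancient gradient flows of elliptic functionals and Morse index}, Amer. J. Math. 144 (2022).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Distance between minimal surfaces and flows}, preprint.

\bibitem{Co} H. O. Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. 131 (1956).

\bibitem{Ed} N. Edelen, \emph{The free-boundary Brakke flow}, J. Reine Angew. Math. 758 (2020).

\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991).

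\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

\bibitem{FL} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. 96 (2014).

\bibitem{GS} Y. Giga and M.-H. Sato, \emph{Neumann problem for singular degenerate parabolic equations}, Differential Integral Equations 6 (1993).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Hu89} G. Huisken, \emph{Non-parametric mean curvature evolution with boundary conditions}, J. Differential Equations 77 (1989).

\bibitem{Hu90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{Hu98} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. 2 (1998).

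\bibitem{Il92} T. Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. 41 (1992).

\bibitem{Il94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem{Il96} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{Si} L. Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987).

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

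\bibitem{ST} H. M. Soner and N. Touzi, \emph{A stochastic representation for mean curvature type geometric flows}, Ann. Probab. 31 (2003).

\bibitem{SWX} A. Sun, Z. Wang and J. Xue, \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\bibitem{Ta} G. Talenti, \emph{Sopra una classe di equazioni ellittiche a coefficienti misurabili}, Ann. Mat. Pura Appl. 69 (1965).

\bibitem{Wi} N. Wickramasekera, \emph{A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 51 (2014).

\end{thebibliography}

\end{document}
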